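\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\ii}{\mathrm i}
\newcommand{\re}{\operatorname{Re}}

\title[Sampling on cyclic groups]{Fourier Ratio and Optimal Sampling on Cyclic Groups via Frequency Rigidity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that $C_\varepsilon r\log n$ random points of $\Z_n$ capture, after normalization, at least the proportion $1-\varepsilon$ of the energy of every function whose squared Fourier ratio is at most $r$. This order is optimal, and it gives uniform, stable recovery of $s$-sparse vectors from $O(s\log n)$ random rows of the discrete Fourier matrix. The two-sided estimate, and hence restricted isometry of order $r$, holds at the additional cost of a factor $O((\log\log 10r)^2)$.

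The best previous count, due to Burstein, Iosevich, and Krause, was $r\log(2r)\log\frac{2en}{r}$. That count is sharp for Walsh matrices, so an improvement must use the cyclic group. We use it to show that the frequencies of an extremal concentrated polynomial are rigid: their coarse positions determine their exact positions up to a small number of parameters.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper concerns the number of random values of a function on $\Z_n$ that are needed to control its energy, when one knows only that its Fourier coefficients are concentrated. The existing bounds apply equally to every bounded orthogonal transform, and in that generality they have reached their limit. Our purpose is to show that the discrete Fourier transform needs fewer samples.

We use counting-measure norms and the unitary transform
\[
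 \widehat f(\xi)=\frac1{\sqrt n}\sum_{x\in\Z_n}f(x)e^{-2\pi\ii x\xi/n},\qquad n\ge2 .
\]
The Fourier ratio of $f\ne0$ is $\operatorname{FR}(f)=\|\widehat f\|_1/\|f\|_2$. For $1\le r\le n$ we put
\[
 \mathcal F_r:=\{f:\Z_n\to\mathbb C:\|\widehat f\|_1^2\le r\|f\|_2^2\},
\]
a class which contains every function with at most $r$ frequencies.

\subsection{The Fourier ratio and sampling on cyclic groups}

Write
\[
 L:=\log n,\qquad L_r:=\log(2r),\qquad L_{n,r}:=\log\frac{2en}r,\qquad L_*:=\min\{L_r,L_{n,r}\}.
\]
Burstein, Iosevich, and Krause \cite[Theorem 1.1]{BIK} proved that, at fixed distortion, a random set preserves the energy of every member of $\mathcal F_r$ once its size exceeds a constant multiple of
\begin{equation}\label{eq:old}
 rL_rL_{n,r}\approx(r\log n)\,L_* .
\end{equation}
Our main theorem removes $L_*$ from the lower energy estimate and replaces it by $\log^2(2+L_*)$ in the upper one.

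\begin{theorem}[Uniform sampling on cyclic groups]\label{thm:main}
Let $0<\varepsilon<\frac14$ and $A_0>0$, and assume that
\begin{equation}\label{eq:count}
 C_{A_0}\varepsilon^{-2}\log^3(1/\varepsilon)\,r\log n\le m\le\frac n2 .
\end{equation}
Let $S\subseteq\Z_n$ contain each point independently with probability $m/n$, or, for integer $m$, let $S$ be a uniform $m$-element set. Each of the following holds with probability at least $1-Cn^{-A_0}$.

\textup{(a)} For every $f\in\mathcal F_r$,
\[
 \frac nm\sum_{x\in S}|f(x)|^2\ge(1-\varepsilon)\|f\|_2^2 .
\]

\textup{(b)} If also $m\ge C_{A_0}\varepsilon^{-1}(r\log n)\log^2(2+L_*)$, then for every $f\in\mathcal F_r$,
\[
 \frac nm\sum_{x\in S}|f(x)|^2\le(1+\varepsilon)\|f\|_2^2 .
\]
\end{theorem}

There is no arithmetic condition on $n$. At fixed distortion, both counts have smaller order than \eqref{eq:old} whenever $r$ and $n/r$ tend to infinity. For $r\approx n^\theta$ with $0<\theta<1$, the count $r\log^2n$ becomes $r\log n$ in (a) and $r\log n(\log\log n)^2$ in (b). Proposition~\ref{prop:necessary} shows that the order $r\log n$ is necessary for all $r$ above an absolute constant. We do not know whether the remaining factor in (b) can be removed.

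Recovery uses only the lower estimate, so it incurs no such factor. Let $T_Sf:=\sqrt{n/m}\,f|_S$, and let $\sigma_s(\widehat f)_1$ be the $\ell^1$ norm of $\widehat f$ after its $s$ largest coordinates are deleted.

\begin{corollary}[Uniform recovery]\label{cor:recovery}
Let $C_{A_0}r\log n\le m\le n/2$, and choose $S$ as in Theorem~\ref{thm:main}. With probability at least $1-Cn^{-A_0}$, the following holds for all $f$, all $\nu\ge0$, and all data $w$ with $\|T_Sf-w\|_2\le\nu$. Any $f^\sharp$ which minimizes $\|\widehat g\|_1$ subject to $\|T_Sg-w\|_2\le\nu$ satisfies
\[
 \|f^\sharp-f\|_2\le\max\Big\{\frac{4\sigma_s(\widehat f)_1}{\sqrt r},\,3\nu\Big\}
 \qquad\text{for every integer }0\le s\le\frac r{16}.
\]
\end{corollary}

Thus $O(s\log n)$ noiseless samples recover all functions with $s$ frequencies exactly. Taking $s=0$ shows that $O(R^2\tau^{-2}\log n)$ samples recover all functions with $\operatorname{FR}(f)\le R$ to relative error $\tau$.

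\subsection{Restricted isometry and the Walsh obstruction}

For $r$-sparse $\widehat f$, the two estimates in Theorem~\ref{thm:main} are the restricted isometry property of order $r$ for the sampled Fourier matrix. At fixed distortion, Cand\`es--Tao \cite{CT} obtained this property with $r\log^6n$ rows. The count was lowered by Rudelson--Vershynin \cite{RV}, Cheraghchi--Guruswami--Velingker \cite{CGV}, and Bourgain \cite{Bourgain}, then to $r\log^2r\log n$ by Haviv--Regev \cite{HR}, and finally to \eqref{eq:old}. The count $s\log n$ for recovery was known for one signal fixed before the sample is drawn \cite{CRT}.

All of these restricted isometry theorems include the Walsh matrix. For that matrix, B\l asiok--Lopatto--Luh--Marcinek--Rao \cite{BLLMR} showed that \eqref{eq:old} is necessary even for uniform recovery, provided that $\min\{r,n/r\}$ exceeds a fixed power of $\log n$. Their introduction records the conjecture that $O(r\log n)$ rows suffice for the discrete Fourier matrix. Theorem~\ref{thm:main} proves the lower half of that conjecture, which is the half needed for recovery, and proves the upper half up to a squared iterated logarithm. Both halves separate the cyclic transform from the Walsh transform.

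\subsection{Frequency rigidity and the role of descent}

The cyclic structure enters through one covering estimate. Let $\mu$ be the uniform probability measure on the group, and let $B_2$ and $B_\infty$ be the unit balls of the real spaces $L^2(\mu)$ and $L^\infty(\mu)$. With $e(t):=e^{2\pi\ii t}$ and $\chi_\xi(x):=e(\xi x/n)$, define
\[
 f_y:=\re\sum_{\xi\in\Z_n}y_\xi\chi_\xi,\qquad
 Y(a,b):=\{y\in\mathbb C^n:\|y\|_1\le a,\ \|y\|_2\le b\}.
\]

\begin{theorem}[Metric entropy]\label{thm:entropy}
For $a,b,\delta>0$ and $M\ge1$, the set $\{f_y:y\in Y(a,b)\}$ is covered by at most $\exp(CMa^2\delta^{-2}\log n)$ translates of $\delta B_\infty+e^{-M}bB_2$.
\end{theorem}

The point is that only one logarithm appears. On $\mathbb F_2^d$, with $n=2^d$, the statement is false: the indicators of subspaces of dimension $\lfloor d/2\rfloor$ already force entropy of order $\log^2n$.

To prove Theorem~\ref{thm:entropy}, we sample frequencies by Maurey's method and extract extremal subpolynomials $F$ from the sample. Extremality makes every frequency of $F$ visible, with its correct phase, in a thresholded function $\phi(F)$. Reading these phases on two adjacent intervals locates the frequencies more accurately, apart from a few directions whose number is controlled by a trace. The improved accuracy allows longer intervals, and the argument repeats.

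The random affine substitution and the use of phases to locate frequencies come from sparse Fourier algorithms \cite{GGIMS,HIKP}. Trace bounds for the number of uncontrolled directions are familiar from the dimension theory of attractors \cite{CF} and from rank bounds for design matrices \cite{BDWY}. A related contrast between $\Z_n$ and $\mathbb F_2^d$ appears in Green's work on random Cayley graphs \cite{Green}.

To pass from entropy to sampling, we use two ideas of \cite{BIK}: one relative-entropy potential pays for corrections at all amplitude levels, and the corrections are counted on the symmetric difference of two samples. Theorem~\ref{thm:entropy} lets us run this descent on a small set of frequencies, and then on a small set of sample points. These two restrictions save the logarithm.

\subsection{Organization and notation}

Theorem~\ref{thm:entropy} is proved in \S\ref{sec:rigidity} and converted into an approximation across all levels in \S\ref{sec:descent}. The sampling argument occupies \S\ref{sec:sampling}, and \S\ref{sec:complements} contains the matching obstruction and an application to subsets of characters.

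Integrals and $L^q$ norms refer to $\mu$, whereas $\mathbb P$ and $\mathbb E$ refer to random choices. We write $y_T$ for $y1_T$. The letters $c,C$ and the constants in $\lesssim$ and $\approx$ are absolute unless stated otherwise.

\section{Frequency rigidity and metric entropy}\label{sec:rigidity}

\subsection{Covering preliminaries}

\begin{lemma}[Three partitions]\label{lem:cover}
Let $h_1,\dots,h_N$ lie in the unit ball of a real Hilbert space, and let $\tau>0$.

\textup{(a)} The unit ball can be split into at most $\exp(C\tau^{-2}\log 2N)$ sets, on each of which every functional $\langle\cdot,h_t\rangle$ oscillates by at most $\tau$.

\textup{(b)} The convex hull of the vectors $\pm h_t$ can be split into at most that many sets of diameter at most $\tau$.

\textup{(c)} If $\tau\le1$, a Euclidean ball of radius $\tau\rho\sqrt N$ in $\R^N$ can be split into at most $e^{C\tau N}$ sets of $\ell^\infty$ diameter at most $\rho$.
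\end{lemma}

\begin{proof}
A standard Gaussian vector $\gamma$ in the span of the $h_t$ satisfies $\mathbb E\max_t|\langle\gamma,h_t\rangle|\lesssim\sqrt{\log2N}$. Thus (a) and (b) are the dual Sudakov and Sudakov inequalities \cite[\S3.3]{LT}. For (c), center the ball at zero and round each coordinate toward zero to a multiple of $\rho/2$. The resulting integer vectors have squared norm at most $4\tau^2N$, so their number is at most $e^{4\tau N}(\sum_{j\in\Z}e^{-j^2/\tau})^N\le e^{C\tau N}$.
\end{proof}

\subsection{Counting rigid frequency sets}

In the next proposition, Parseval's identity leaves at most $\alpha/\kappa^2$ choices for each frequency once $\phi(F)$ is known. The assertion is that little is lost when $F$ is unknown.

\begin{proposition}[Frequency rigidity]\label{prop:rigid}
Let $p\ge5$ be prime and $D\ge2$. Let $\phi\in C^1(\R)$ vanish on $[-1,1]$, and suppose that $\phi'$ is $D$-Lipschitz with $0\le\phi'\le1$. Let $k\ge1$ be an integer, and let $\lambda,\kappa,\alpha,d>0$ satisfy
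\begin{equation}\label{eq:parameters}
 \lambda^2k\log p\le1,\qquad\lambda k\le d,\qquad\alpha^2\log p\le D^2\kappa^2k .
\end{equation}
Let $\mathcal X$ consist of the tuples $(\xi_1,\dots,\xi_k)\in\Z_p^k$ for which there are unimodular $z_j$ such that $F=\lambda\re\sum_jz_j\chi_{\xi_j}$ obeys
\begin{equation}\label{eq:core}
 \begin{gathered}
 \kappa_j:=z_j\int\phi(F)\chi_{\xi_j}\in[\kappa,\infty)\qquad(1\le j\le k),\\
 \lambda k\int\phi'(F)\le d\kappa,\qquad4\int_{|F|>1/2}F^2\le\alpha .
 \end{gathered}
\end{equation}
Then $|\mathcal X|\le(D^C\alpha/\kappa^2)^kp^{Cd}$.
\end{proposition}

\begin{proof}
Assume $\mathcal X\neq\emptyset$, and fix admissible phases for each tuple. By \eqref{eq:core}, each of
\[
 \int|\phi(F)|,\qquad\int\phi(F)^2,\qquad\int\phi'(F)^2,\qquad\mu(|F|>\tfrac12)
\]
is at most $\alpha$. In particular $\kappa\le\alpha$ and $B:=\alpha/\kappa^2\ge1$. With $c_0>0$ a sufficiently small absolute constant, put
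\[
 \eta_0:=c_0D^{-20},\qquad\eta_{i+1}:=\eta_i^{14/13},\qquad T_i:=\lceil B\eta_i^{-5}\rceil,
\]
and let $i_*$ be the first index with $\eta_{i_*}/T_{i_*}<1/p$. For $i<i_*$ we have $T_i\le p$ and $\eta_i\ge1/p$.

\smallskip\noindent\emph{Step 1: a typical progression.}
Choose $x_0,u\in\Z_p$ independently and uniformly. Fix a tuple and an index $i<i_*$, write $\eta=\eta_i$ and $T=T_i$, and let $I$ be either of the integer intervals $[1,T]$ and $[T+1,2T]$. The points $x_t:=x_0+ut$, $t\in I$, are uniform and pairwise independent. The functions $X_j:=z_j\phi(F)\chi_{\xi_j}-\kappa_j$ have mean zero and variance at most $\alpha$. By Minkowski's inequality,
\[
 \zeta_{j,I}:=\sum_{l\ge0}\frac1{l!}\Big|\frac1T\sum_{t\in I}\Big(\frac t{2T}\Big)^lX_j(x_t)\Big|
 \qquad\text{satisfies}\qquad\mathbb E\zeta_{j,I}^2\le\frac{e^2\alpha}T\le e^2\eta^5\kappa^2 .
\]
The inequalities of Markov and Chebyshev now show that, outside an event of probability $O(\eta)$, both intervals satisfy
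\begin{equation}\label{eq:typical}
 \sum_j\zeta_{j,I}^2\le\eta^4\kappa^2k,\qquad
 \frac1T\sum_{t\in I}\phi'(F(x_t))\le\int\phi'(F)+\kappa,\qquad
 \frac1T\sum_{t\in I}1_{|F(x_t)|>1/2}\le2\alpha .
\end{equation}
These failure probabilities sum over $i$ to at most $\frac14$, and $\mathbb P(u=0)\le\frac14$. We may therefore fix $x_0$ and $u\ne0$ so that at least half of the tuples satisfy \eqref{eq:typical} for all $i<i_*$. Discard the other tuples.

Define $\vartheta_j,\omega_j\in\R/\Z$ by $z_j\chi_{\xi_j}(x_t)=e(\vartheta_j+\omega_jt)$, so that $\omega_j=u\xi_j/p$. Call a set of tuples an \emph{$i$-cell} if, for any two members and every $j$, the values of $\vartheta_j$ are within $\eta_i$ and the values of $\omega_j$ are within $\eta_i/T_i$. The tuples can be split into at most $(CB\eta_0^{-7})^k$ $0$-cells, and an $i_*$-cell has at most one member. We claim that, for $i<i_*$, an $i$-cell splits into at most
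\begin{equation}\label{eq:split}
 \exp\big(CD^4\eta_i^{0.2}k+Cd\log(1/\eta_i)\big)
\end{equation}
$(i+1)$-cells. This will prove the proposition, since $D^4\sum_i\eta_i^{0.2}\lesssim1$ and $\sum_{i<i_*}\log(1/\eta_i)\le14\log p$.

\smallskip\noindent\emph{Step 2: reading the phases.}
Fix an $i$-cell and one member, with data $\vartheta_j^0,\omega_j^0$, and put $e_j(t):=e(\vartheta_j^0+\omega_j^0t)$. Each member of the cell corresponds to a vector $v\in[-\eta,\eta]^{2k}$, and its polynomial along the progression is
\[
 F_v(t)=\lambda\re\sum_je(\beta_j^v(t))e_j(t),\qquad\beta_j^v(t):=v_{j,0}+v_{j,1}\frac tT .
\]
For a real function $g$ on $[1,2T]$, define
\[
 \mathcal Ag:=\Big(\frac1T\sum_{t\in I}g(t)e_j(t)\Big)_{j,I}=\frac1T\sum_{t=1}^{2T}g(t)a_t\in\mathbb C^{2k},
\]
where the vectors $a_t$ so defined have norm $\sqrt k$. We regard $\mathbb C^{2k}$ as a real Euclidean space. By the definition of $X_j$,
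\[
 (\mathcal A\phi(F_v))_{j,I}=\frac1T\sum_{t\in I}e(-\beta_j^v(t))\big(\kappa_j+X_j(x_t)\big).
\]
Since $4\pi\eta\le1$, expanding the exponential in powers of $t/(2T)$ bounds the contribution of $X_j$ by $\zeta_{j,I}$. By symmetry about the midpoint $t_I$ of $I$, the contribution of $\kappa_j$ is $\rho\,e(-\beta_j^v(t_I))$ for a real number $\rho\ge\kappa/2$. If $\rho,\rho'\ge\kappa/2$ and $|\beta-\beta'|\le\frac14$, then
\[
 |\rho e(\beta)-\rho'e(\beta')|\ge\rho|\sin2\pi(\beta-\beta')|\ge2\kappa|\beta-\beta'| .
\]
The two midpoints lie in $[0,2T]$ and differ by $T$, so $v$ is a uniformly bounded linear function of the numbers $\beta_j^v(t_I)$. Using \eqref{eq:typical}, we obtain for any two members
\begin{equation}\label{eq:invert}
 \kappa\|v-v'\|_2\le C_1\|\mathcal A\phi(F_v)-\mathcal A\phi(F_{v'})\|_2+C_1\eta^2\kappa\sqrt k .
\end{equation}

\smallskip\noindent\emph{Step 3: linearization.}
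Write $F_v=F_0+G_v+N_v$, where
\[
 G_v(t):=\lambda\re\sum_j2\pi\ii\beta_j^v(t)e_j(t)=\langle v,h_t\rangle,\qquad\|h_t\|_2\lesssim\lambda\sqrt k .
\]
The entire function $z\mapsto e(v_{j,0}+4v_{j,1}z)-1-2\pi\ii(v_{j,0}+4v_{j,1}z)$ is $O(\eta^2)$ on $|z|=1$. Its Taylor coefficients $c_{j,l}$ therefore satisfy $\sum_{j,l}|c_{j,l}|^2\lesssim\eta^4k$. Moreover,
\[
 N_v(t)=\lambda\re\sum_{j,l}c_{j,l}\Big(\frac t{4T}\Big)^le_j(t),\qquad1\le t\le2T,
\]
is a real linear functional of $(c_{j,l})$ of norm $O(\lambda\sqrt k)$. Two applications of Lemma~\ref{lem:cover}(a) split the cell into at most $\exp(C\eta^{0.2}\lambda^2k^2\log p)\le\exp(C\eta^{0.2}k)$ parts on which
\[
 |G_v-G_{v'}|\le\eta^{0.9},\qquad|N_v-N_{v'}|\le\eta^{1.9}\qquad\text{throughout }[1,2T].
\]
Fix one part and a member $v^*$ of it, and put $w:=\phi'(F_{v^*})$. Taylor's formula gives
\begin{equation}\label{eq:linear}
 \phi(F_v)=\phi(F_{v^*})+wG_{v-v^*}+R_v,\qquad|R_v|\lesssim D\eta^{1.8}1_{|F_{v^*}|>1/2}.
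\end{equation}
The indicator is justified because $|F_{v^*}|\le\frac12$ forces $|F_v|\le1$, and then all terms vanish. By \eqref{eq:typical}, $\mathcal AR_v$ lies in $CD\eta^{1.8}\alpha$ times the convex hull of the vectors $\pm a_t$. Lemma~\ref{lem:cover}(b) and \eqref{eq:parameters} split the part into at most
\[
 \exp(CD^2\eta^{0.2}\alpha^2\kappa^{-2}\log p)\le\exp(CD^4\eta^{0.2}k)
\]
pieces on which
\begin{equation}\label{eq:remainder}
 \|\mathcal AR_v-\mathcal AR_{v'}\|_2\le\eta^{1.7}\kappa\sqrt k .
\end{equation}

\smallskip\noindent\emph{Step 4: the trace bound.}
The map $\mathcal Lv:=\mathcal A(wG_v)=\frac1T\sum_tw(t)\langle v,h_t\rangle a_t$ is a sum of maps of rank one. By \eqref{eq:parameters}--\eqref{eq:typical}, its singular values $s_l$ satisfy
\[
 \sum_ls_l\lesssim\frac{\lambda k}T\sum_{t=1}^{2T}w(t)\lesssim d\kappa .
\]
Hence $O(d)$ of them exceed $\kappa/(2C_1)$. Let $\Pi$ be the orthogonal projection onto the corresponding right singular vectors. The vectors $\mathcal L\Pi v$ lie in an ellipsoid whose semiaxes $s_l\eta\sqrt{2k}$ all exceed $\eta^2\kappa\sqrt k$. By the volume bound for covering numbers, we can split each piece into at most
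\[
 \prod_{s_l>\kappa/(2C_1)}\frac{Cs_l}{\eta\kappa}\le\exp\Big(Cd\log\frac1\eta+\sum_l\frac{s_l}\kappa\Big)\le\exp\Big(C'd\log\frac1\eta\Big)
\]
sets on which $\|\mathcal L\Pi(v-v')\|_2\le\eta^2\kappa\sqrt k$. On such a set, \eqref{eq:invert}--\eqref{eq:remainder} give
\[
 \kappa\|v-v'\|_2\le\frac\kappa2\|v-v'\|_2+C\eta^{1.7}\kappa\sqrt k ,
\]
so its diameter is $O(\eta^{1.7}\sqrt k)$. Lemma~\ref{lem:cover}(c) splits it into at most $\exp(C\eta^{0.2}k)$ sets of $\ell^\infty$ diameter at most $\eta^{1.5}$. These are $(i+1)$-cells, because $\eta^{1.5}\le\eta_{i+1}$ and
\[
 \frac{\eta^{1.5}}T\le\frac{\eta^{6.5}}B\le\frac{\eta^{84/13}}{2B}\le\frac{\eta_{i+1}}{T_{i+1}} .
\]
Multiplying the four counts proves \eqref{eq:split}.
\end{proof}

We next show that a random sample of frequencies decomposes into tuples of the kind just counted, together with a negligible remainder.

\subsection{Extremal subpolynomials and the entropy estimate}

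Let $\mathcal V:=(\Z_n\times\{\pm1,\pm\ii\})\cup\{*\}$, and put $\psi_{(\xi,\sigma)}:=\sigma\chi_\xi$ and $\psi_*:=0$. For $y\in Y(a,b)$, define a probability distribution on $\mathcal V$ by $Q_y(\xi,\sigma):=(\re\bar\sigma y_\xi)_+/(2a)$, with the remaining mass at $*$. Then
\begin{equation}\label{eq:represent}
 f_y=2a\sum_vQ_y(v)\re\psi_v,\qquad\sum_\sigma Q_y(\xi,\sigma)\le\frac{|y_\xi|}{\sqrt2\,a},\qquad\sum_{v\ne*}Q_y(v)^2\le\frac{b^2}{4a^2}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:entropy}]
Suppose first that $n=p\ge5$ is prime. One translate suffices if $a\le\delta$. After scaling and increasing $M$ by a constant, it is therefore enough to assume $a\ge1$ and find a cover by $\exp(CMa^2L)$ translates of $18B_\infty+12e^{-M}bB_2$. Put $R:=a^2/b^2$ and $s:=\lceil C_2a^2L\rceil$, with $C_2$ large.

\smallskip\noindent\emph{Step 1: sampling frequencies.}
Draw $v_1,\dots,v_s$ independently from $Q_y$. Each of the following has probability at least $0.9$:
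\begin{gather}
 \Big\|f_y-\frac{2a}s\sum_j\re\psi_{v_j}\Big\|_{L^\infty}\le1,\label{eq:E1}\\
 \prod_{j:v_j\ne*}(1+RQ_y(v_j))\le10\cdot2^s,\label{eq:E2}\\
 \frac as\sum_j\Big|\int u\psi_{v_j}\Big|\le\frac14\|u\|_{L^1}+20b\|u\|_{L^2}\quad\text{for all real }u.\label{eq:E3}
\end{gather}
The first follows from Hoeffding's inequality and a union bound, and the second from \eqref{eq:represent} and Markov's inequality. For the third, normalize the right side to be one and majorize each modulus by $|\re|+|\operatorname{Im}|$. For fixed $u$, the mean of the majorant is at most $\sum_\xi|y_\xi||\int u\chi_\xi|\le b\|u\|_{L^2}\le\frac1{20}$. By symmetrization and the contraction principle \cite[Lemma 6.3 and Theorem 4.12]{LT}, its expected maximal deviation from the mean is at most
\[
 \frac{Ca}s\,\mathbb E\Big\|\sum_j\pm\psi_{v_j}\Big\|_{L^\infty}\le C'a\sqrt{L/s}\le\frac1{20},
\]
where the signs are independent. Markov's inequality gives \eqref{eq:E3}.

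Fix an outcome satisfying all three conditions, and write $v_j=(\xi_j,\sigma_j)$ when $v_j\ne*$. For a set $A$ of such indices and unimodular $z_j$, put
\[
 F_{A,z}:=\frac a{\rho(|A|)}\re\sum_{j\in A}z_j\chi_{\xi_j},\qquad\rho(k):=s+\sqrt{sk}\in[s,2s].
\]
For $F=F_{A,z}$ and $u=F1_{|F|>1/2}$, \eqref{eq:E3} gives $\|u\|_{L^2}^2=\int uF\le\frac12\|u\|_{L^2}^2+20b\|u\|_{L^2}$. Consequently
\begin{equation}\label{eq:alpha}
 4\int_{|F|>1/2}F^2\le\alpha:=6400b^2 .
\end{equation}

\smallskip\noindent\emph{Step 2: extracting extremal sets.}
Let $q:=\lceil4M\rceil$, and define $\phi$ and $\Psi$ by
\[
 \phi'(t)=\min\{1,(|t|-1)_+^q\},\qquad\Psi'=\phi,\qquad\phi(0)=\Psi(0)=0 .
\]
Then $\Psi$ is convex, $\phi'$ is $q$-Lipschitz, and
\begin{equation}\label{eq:Psi}
 \tfrac12(|t|-2)_+^2\le\Psi(t)\le t\phi(t),\qquad\phi'(t)\le2(q+1)t\phi(t)+e^{-2M}1_{|t|>1}.
\end{equation}
For the last inequality, consider $|t|\ge\frac32$ and $|t|<\frac32$ separately.

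Start with $U=\{j:v_j\ne*\}$. As long as $\int\Psi(F_{U,\sigma})>e^{-2M}b^2$, choose $A\subseteq U$ and $z$ maximizing $\int\Psi(F_{A,z})$, and delete the nonempty set $A$ from $U$. Let $A^*$ be the union of the deleted sets. For the final $U$ we have $|\frac{2a}s\sum_{j\in U}\re\psi_{v_j}|\le4|F_{U,\sigma}|$, so \eqref{eq:E1} and \eqref{eq:Psi} imply
\begin{equation}\label{eq:record}
 f_y-\frac{2a}s\sum_{j\in A^*}\re\psi_{v_j}\in9B_\infty+6e^{-M}bB_2 .
\end{equation}

Consider one maximizer $F=F_{A,z}$, and put $k=|A|$, $\theta=k/s$, and $\mathcal E=\int F\phi(F)$. By \eqref{eq:alpha} and \eqref{eq:Psi},
\[
 e^{-2M}b^2\le\mathcal E\le\alpha,\qquad\int\phi'(F)\lesssim M\mathcal E .
\]
Convexity gives $\int\phi(F)(\widetilde F-F)\le0$ for every competitor $\widetilde F$. Varying $z_j$ shows that $\kappa_j:=z_j\int\phi(F)\chi_{\xi_j}$ is real and nonnegative. Removing $j$ from $A$ produces the competitor $\widetilde F=(\rho(k)F-a\re z_j\chi_{\xi_j})/\rho(k-1)$, whence
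\[
 a\kappa_j\ge(\rho(k)-\rho(k-1))\mathcal E\ge\frac{\mathcal E}{2\sqrt\theta}.
\]
Round $\mathcal E$ down to a number $\mathcal E_0=2^le^{-2M}b^2$ with $l\ge0$ an integer. There are $O(M)$ possible values. The hypotheses of Proposition~\ref{prop:rigid} now hold with
\[
 \lambda=\frac a{\rho(k)},\qquad\kappa=\frac{\mathcal E_0}{2a\sqrt\theta},\qquad d=CMa^2\theta,\qquad D=Ce^{2M}.
\]
Indeed, $\lambda^2kL\le a^2L/s\le1$ and $\lambda k\le a\theta\le d$, while $\lambda k\int\phi'(F)\lesssim Ma^2\theta^{3/2}\kappa$ and $\alpha^2L/\kappa^2\lesssim e^{4M}a^2\theta L\le e^{4M}k$. Also $\alpha/\kappa^2\lesssim e^{4M}\theta R$ and $dL\lesssim Mk$. Thus the frequency tuple of a deleted $k$-element set belongs to a family, independent of $y$, of size at most $(e^{CM}Rk/s)^k$.

\smallskip\noindent\emph{Step 3: counting records.}
Call $(A^*,(v_j)_{j\in A^*})$ the \emph{record} of the outcome, and give it weight $R^{-|A^*|}$. There are $2^s$ sequences of positive integers with sum at most $s$. Summing over the sizes $k_i$ of the deleted sets, we find that the records arising from all $y$ have total weight at most
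\[
 \sum_{(k_i)}\prod_i\binom s{k_i}\Big(\frac{4e^{CM}k_i}s\Big)^{k_i}\le e^{C'Ms}.
\]
Let $\mathcal W_y$ be the set of records of the outcomes satisfying \eqref{eq:E1}--\eqref{eq:E3} for a given $y$. Such a record has probability at most $\prod_{j\in A^*}Q_y(v_j)$, which by \eqref{eq:E2} is at most $10\cdot2^s$ times its weight. Hence $\mathcal W_y$ has weight at least $2^{-s}/20$. A maximal family of vectors with pairwise disjoint $\mathcal W_y$ therefore has at most $e^{CMs}$ members. Every $y$ shares a record with one of them, and \eqref{eq:record} gives the required cover.

\smallskip\noindent\emph{Step 4: arbitrary $n$.}
Choose a prime $3n<p<6n$, and put $w:=\frac1n1_{[0,2n)}*1_{(-n,0]}$ on $\Z$. Then $0\le w\le1$, $w=1$ on $[0,n)$, and $w$ is supported in $(-n,2n)$, which we identify with a subset of $\Z_p$. The function $w(x)e(\xi x/n)$ is $\frac1n$ times a convolution of functions with $\ell^2$ norms $\sqrt{2n}$ and $\sqrt n$. Its coefficients in the characters of $\Z_p$ therefore have $\ell^1$ norm at most $\sqrt2$. By this and Parseval's identity, $w(x)\sum_\xi y_\xi e(\xi x/n)$ has its coefficient vector in the class $Y(\sqrt2a,b)$ for $\Z_p$. Restriction to $[0,n)$ increases normalized $L^2$ norms by a factor at most $\sqrt6<e$. The prime case, with $M+1$ in place of $M$, completes the proof.
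\end{proof}

\section{Containers and entropic descent}\label{sec:descent}

Put $\delta_k:=2^{-k}$. Applying Theorem~\ref{thm:entropy} separately at each accuracy $\delta_k$ would lose a factor equal to the number of levels. The aim of this section is to pay for all levels at once.

A \emph{code} on a set is a function $H$ with values in $[0,\infty]$ and $\sum_ge^{-H(g)}\le1$. We call $H(g)$ the \emph{length} of $g$. A member of a finite family $\mathcal G$ can be given length $\log|\mathcal G|$, and a positive integer $k$ can be given length $k$. Lengths add when objects are described in succession, even if each code depends on the preceding objects. An object determined by a description inherits the least length of such a description. Our codes never depend on the target $y$. We shall repeatedly use
\begin{equation}\label{eq:geometric}
 \sum_k\delta_k^2\sum_{l\le k}c_l\le\frac43\sum_l\delta_l^2c_l\qquad(c_l\ge0).
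\end{equation}

\subsection{Descent on prescribed sets}

The following is a form of the correction bound in \cite[\S2]{BIK}, with the frequencies and the test points both restricted.

\begin{lemma}[Localized descent]\label{lem:descent}
Let $\Lambda,X_1,\dots,X_K\subseteq\Z_n$, $0<\tau\le1$, and $0<\gamma\le\frac12$. For every $y\in Y(1,b)$ supported in $\Lambda$, there are functions $h_k$ with $|f_y-h_k|\le\tau\delta_k$ on $X_k$. In a code depending only on $\Lambda,\tau,\gamma,X_1,\dots,X_k$, the function $h_k$ has length $H_k$, where
\[
 \sum_k\delta_k^2H_k\lesssim\tau^{-2}\log(2+2|\Lambda|b^2)\log\frac1\gamma+\gamma\sum_k\delta_k^2|X_k| .
\]
\end{lemma}

\begin{proof}
We may assume $\Lambda\ne\emptyset$. Let $P$ give mass $\frac12$ to $*$ and spread the remaining mass uniformly over $\Lambda\times\{\pm1,\pm\ii\}$. By Jensen's inequality and \eqref{eq:represent} with $a=1$,
\[
 D_{\rm KL}(Q_y\|P):=\sum_vQ_y(v)\log\frac{Q_y(v)}{P(v)}\le\log\sum_v\frac{Q_y(v)^2}{P(v)}\le\log(2+2|\Lambda|b^2).
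\]
Let $h:=2\sum_vP(v)\re\psi_v$, and process $k=1,\dots,K$ in order. While some $x\in X_k$ and some sign $\sigma$ satisfy $\sigma(f_y(x)-h(x))>\tau\delta_k$, multiply $P(v)$ by $\exp(2\sigma\beta\re\psi_v(x))$, where $\beta=\tau\delta_k/4$, and renormalize. By Hoeffding's lemma, the relative entropy changes by at most
\[
 -\sigma\beta(f_y(x)-h(x))+2\beta^2\le-\tau^2\delta_k^2/8 .
\]
Relative entropy is nonnegative, so the numbers $d_k$ of updates satisfy $\sum_k\delta_k^2d_k\le8\tau^{-2}\log(2+2|\Lambda|b^2)$.

Let $h_k$ be the function $h$ at the end of level $k$. The updates commute, so $h_k$ is determined by the multisets of pairs $(x,\sigma)$ used at the levels $l\le k$. The sum of $\gamma^{|\mathcal C|}$ over all multisets $\mathcal C$ in $X_l\times\{\pm1\}$ is $(1-\gamma)^{-2|X_l|}\le e^{4\gamma|X_l|}$. Level $l$ may thus be given length $d_l\log(1/\gamma)+4\gamma|X_l|$, and \eqref{eq:geometric} finishes the proof.
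\end{proof}

The initial entropy is small when $|\Lambda|$ is not much larger than $b^{-2}$. We now use Theorem~\ref{thm:entropy} to find such sets, which we call containers.

\subsection{Containers for the frequencies}

\begin{lemma}[Containers]\label{lem:container}
Let $0<\delta\le1$, $b>0$, and $M\ge1$. There is a family of at most $\exp(CM\delta^{-2}L)$ subsets of $\Z_n$ which includes, for every $y\in Y(1,b)$, a set $\Lambda$ with
\[
 f_{y_{\Lambda^c}}\in\delta B_\infty+e^{-M}bB_2,\qquad|\Lambda|\lesssim e^{2M}b^{-2}\|y_\Lambda\|_1 .
\]
\end{lemma}

\begin{proof}
Let $\|\cdot\|$ be the norm with unit ball $\delta B_\infty+e^{-M}bB_2$. Start with $\Lambda=\emptyset$. While $\|f_{y_{\Lambda^c}}\|>1$, choose $T\subseteq\Lambda^c$ with $y_T\ne0$ maximizing $\|f_{y_T}\|/\|y_T\|_1^{1/4}$. Put $a=\|y_T\|_1$ and $t=\|f_{y_T}\|$. Then $a^{1/4}\le t\le a/\delta$, so $a\ge\delta^2$. Define
\[
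 j:=\lceil a/\delta^2\rceil,\qquad\bar a:=j\delta^2\in[a,2a],\qquad\bar t:=(\bar a/2)^{1/4}\le\min\{t,1\}.
\]
By Theorem~\ref{thm:entropy}, the functions associated with $Y(\bar a,b)$ have a $\bar t/4$-net for $\|\cdot\|$, fixed once $j$ is given, whose cardinality has logarithm at most
\[
 C\Big(M+\log\frac4{\bar t}\Big)\frac{\bar a^2L}{\bar t^2\delta^2}=2C\Big(M+\log\frac4{\bar t}\Big)\bar t^2jL\lesssim MjL .
\]
For each net point $g$, fix a function $u$ of dual norm at most one with $\int ug=\|g\|$, and put
\[
 \Gamma_g:=\Big\{\xi:\Big|\int u\chi_\xi\Big|>\frac{\bar t}{4\bar a}\Big\}.
\]
Since $\|u\|_{L^2}\le e^M/b$, Parseval's identity gives $|\Gamma_g|\le32\bar ae^{2M}b^{-2}$.

Take $g$ within $\bar t/4$ of $f_{y_T}$. Then $\int uf_{y_T}\ge t/2$, and the frequencies outside $\Gamma_g$ contribute at most $t/4$. Hence $\|f_{y_{T\cap\Gamma_g}}\|\ge t/4$, and the maximality of $T$ forces $\|y_{T\cap\Gamma_g}\|_1\ge a/256$. Add $\Gamma_g$ to $\Lambda$ and repeat.

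The sets $T\cap\Gamma_g$ from different steps are disjoint, so the process ends with $\sum\bar a\le512\|y_\Lambda\|_1$. This proves the size bound, and also $\sum j\le512\delta^{-2}$. Since $\Lambda$ is determined by the sequence of pairs $(j,g)$, there are at most $2^{512/\delta^2}\exp(CM\delta^{-2}L)$ possibilities.
\end{proof}

\subsection{Approximation across all levels}

Call real functions $g_0,\dots,g_K$ a \emph{chain} if $g_0=0$ and $|g_k-g_{k-1}|\le3\delta_k$ pointwise. Then $|g_K-g_k|\le3\delta_k$. For $y\in Y(1,b)$, the sequence $0,f_y,\dots,f_y$ is a chain. Any two chains satisfy
\begin{equation}\label{eq:chains}
 |g_K-g_K'|^2\le4\delta_K^2+256\sum_k\delta_k^21_{|g_k-g_k'|>2\delta_k},
\end{equation}
because $|g_K-g'_K|\le8\delta_{k-1}$ at a point where $k$ is the first index with a nonzero indicator.

\begin{proposition}[One budget for all levels]\label{prop:approx}
Let $b>0$, $M\ge1$, and $K\ge1$. There is a code $H$ on real functions such that every $y\in Y(1,b)$ admits a chain with
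\begin{equation}\label{eq:approx}
 \sum_{k=1}^K\delta_k^2H(g_k)\le C_*ML,\qquad\sum_{k=1}^K\delta_k^2\,\mu(|f_y-g_k|>\delta_k)\le e^{-M}b^2,
\end{equation}
where $C_*$ is absolute.
\end{proposition}

\begin{proof}
We first omit the chain condition and argue by induction on $K$, for all $b$ and $M$ simultaneously. For $K\le0$ there is nothing to prove. Let $N=2^{j_0}\ge8$ be an absolute constant to be chosen, and put $M':=M+\log(204N)\le5M\log N$.

Set $\Lambda_0=\emptyset$. Apply Lemma~\ref{lem:container} to $y_{\Lambda_{k-1}^c}$ with parameters $\delta_k/8$ and $M'$, and let $\Lambda_k$ be the union of $\Lambda_{k-1}$ and the resulting set. Summing the bounds of that lemma shows that $|\Lambda_k|b^2\lesssim e^{2M'}$ and that $\Lambda_k$ has length $O(M'\delta_k^{-2}L)$. Divide $\{1,\dots,K\}$ into at most $2N$ intervals on which $\lfloor N\|y_{\Lambda_k}\|_1\rfloor$ is constant. For one such interval $[k_0,k_1]$, write
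\[
 y=y'+y''+y''',\qquad y':=y_{\Lambda_{k_0}},\quad y'':=y_{\Lambda_{k_1}\setminus\Lambda_{k_0}},\quad y''':=y_{\Lambda_{k_1}^c}.
\]
In the next three paragraphs, sums run over $k_0\le k\le k_1$.

Apply Lemma~\ref{lem:descent} to $y'$ with $X_k=\Z_n$, $\tau=\frac12$, and $\gamma=1/n$. It gives $h_k$ with $|f_{y'}-h_k|\le\delta_k/2$ everywhere. Including the descriptions of $k_0$, $k$, and $\Lambda_{k_0}$, the lengths satisfy $\sum\delta_k^2H_k\lesssim M'L$.

Next, $Ny''\in Y(1,Nb)$. The inductive hypothesis, with $M'$ and $K-j_0+2$ levels, gives approximations $\widetilde g_l$ to $Nf_{y''}$ and a code $\widetilde H$. Put $g_k'':=\widetilde g_{k-j_0+2}/N$. If $k-j_0+2\le0$, put $g_k''=0$ instead, which needs no description and has error at most $1/N\le\delta_k/4$. Since $\delta_{k-j_0+2}=N\delta_k/4$,
\[
 \sum\delta_k^2\widetilde H(\widetilde g_{k-j_0+2})\le\frac{16}{N^2}C_*M'L,\qquad\sum\delta_k^2\,\mu(|f_{y''}-g_k''|>\delta_k/4)\le16e^{-M'}b^2 .
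\]

Finally, $|f_{y'''}|\le\delta_{k_1}/8+|u|$ for some $u$ with $\|u\|_{L^2}\le e^{-M'}b$. Geometric summation gives $\sum\delta_k^2\mu(|u|>\delta_k/8)\le86e^{-M'}b^2$.

Put $g_k:=h_k+g_k''$. Summing over the intervals bounds the second sum in \eqref{eq:approx} by $204Ne^{-M'}b^2=e^{-M}b^2$, and the first by
\[
 \Big(CN\log N+\frac{160\log N}NC_*\Big)ML .
\]
Choose $N$ with $160\log N\le N/2$, and then $C_*\ge2CN\log N$. This closes the induction.

To obtain a chain, use this result with $M+1$. Set $\bar g_0=0$, and let $\bar g_k(x)$ be the point nearest to $g_k(x)$ within distance $3\delta_k$ of $\bar g_{k-1}(x)$. If $|f_y(x)-g_l(x)|\le\delta_l$ for all $1\le l\le k$, then $\bar g_k(x)=g_k(x)$. Also $\bar g_k$ is determined by $k,g_1,\dots,g_k$. By \eqref{eq:geometric}, the chain $(\bar g_k)$ satisfies \eqref{eq:approx} with a larger $C_*$.
\end{proof}

\section{Proofs of the sampling and recovery estimates}\label{sec:sampling}

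In this section the constants in $\lesssim$ and $O(\cdot)$ may depend on $A_0$. Until the final subsection, $S$ is a Bernoulli sample. Put
\[
 b:=r^{-1/2},\qquad W:=mb^2,\qquad t_0:=(A_0+1)L,\qquad M_0:=4\log(1/\varepsilon),
\]
and fix $K$ with $\delta_K\le b/n$. As \eqref{eq:count} permits, assume
\begin{equation}\label{eq:W}
 W\ge3t_0\varepsilon^{-2}\log^3(1/\varepsilon).
\end{equation}

\subsection{Probability preliminaries}

\begin{lemma}[Union bounds for codes]\label{lem:union}
\textup{(a)} Let a random set $A$ contain the points $x$ independently with probabilities $\pi(x)$. Fix $\beta>0$ and a code $H$ on sets. With probability at least $1-e^{-t_0}$, every set $U$ satisfies
\[
 \beta|A\cap U|\le(e^\beta-1)\sum_{x\in U}\pi(x)+H(U)+t_0 .
\]
\textup{(b)} Let $\sigma_x$ be independent uniform signs, and fix a code $H$ on real functions. With probability at least $1-2e^{-t_0}$, every $g$ of finite length satisfies $|\sum_x\sigma_xg(x)|\le\|g\|_2\sqrt{2(H(g)+t_0)}$.
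\end{lemma}

\begin{proof}
The exponential Markov inequality bounds the failure probability by $e^{-H(U)-t_0}$ for one $U$, and by $2e^{-H(g)-t_0}$ for one $g$. Sum these bounds.
\end{proof}

\subsection{The truncated energy}

For each $y\in Y(1,b)$, write $f=f_y$, fix a chain from Proposition~\ref{prop:approx} with $M=M_0$, and put $G:=g_K$. Define
\[
 U_k:=\{|g_k|>2\delta_k\}\quad(1\le k<K),\qquad U_K:=\Z_n,\qquad V_k:=U_k\setminus\bigcup_{l<k}U_l .
\]
The sets $V_k$ partition $\Z_n$, and $|G|\le|g_{k-1}|+3\delta_{k-1}\le10\delta_k$ on $V_k$. The truncated energy is
\[
 q_y:=\sum_k1_{V_k}\min\{f^2,400\delta_k^2\}.
\]
Wherever $q_y\ne f^2$ we have $|f|\ge2|G|$. Together with \eqref{eq:chains} and \eqref{eq:approx}, this gives
\begin{equation}\label{eq:truncation}
 0\le f^2-q_y\le4(f-G)^2,\qquad\int(f-G)^2\lesssim\varepsilon b^2 .
\end{equation}
For $k<K$, each point of $U_k$ has $|f|>\delta_k$ or $|f-g_k|>\delta_k$. Therefore
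\begin{equation}\label{eq:envelope}
 \sum_k\delta_k^2\mu(U_k)\lesssim b^2 .
\end{equation}

\begin{proposition}[Sampling the truncated energy]\label{prop:truncated}
With probability at least $1-Cn^{-A_0}$,
\[
 \Big|\sum_{x\in S}q_y(x)-m\int q_y\Big|\lesssim\varepsilon W\qquad\text{for all }y\in Y(1,b).
\]
\end{proposition}

\begin{proof}
Let $S'$ be an independent copy of $S$. Since $0\le q_y\le f^2\le1$, the sum $\sum_{S'}q_y$ has variance at most $W$. It thus lies within $\varepsilon W$ of its mean with probability at least $\frac12$. Applying this to a violating $y$ chosen from $S$, we see that it suffices to bound $|\sum_Sq_y-\sum_{S'}q_y|$ uniformly by $O(\varepsilon W)$, at the price of doubling the failure probability. Conditional on $A:=S\triangle S'$, this difference is $|\sum_{x\in A}\sigma_xq_y(x)|$ with independent uniform signs.

The set $U_k$ is determined by $k$ and $g_k$. By Lemma~\ref{lem:union}(a) with $\beta=1$ and \eqref{eq:envelope}, outside an event of probability $e^{-t_0}$,
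\begin{equation}\label{eq:active}
 \sum_k\delta_k^2|A\cap V_k|\lesssim W+M_0L\lesssim W\qquad\text{for all }y.
\end{equation}
Fix such an $A$, and let $J:=\lceil\log_2(1/\varepsilon)\rceil$. For $0\le j\le J$, apply Lemma~\ref{lem:descent} with $\Lambda=\Z_n$, $X_k=A\cap V_k$, $\tau=2^{-j}$, and $\gamma=\varepsilon^2$, obtaining functions $h_{j,k}$. Put
\[
 q_{j,k}:=1_{A\cap V_k}\min\{h_{j,k}^2,400\delta_k^2\},\qquad q_{-1,k}:=0,\qquad\Delta_{j,k}:=q_{j,k}-q_{j-1,k}.
\]
On $A\cap V_k$ we have $|q_{j,k}-q_y|\le40\cdot2^{-j}\delta_k^2$, and hence $|\Delta_{j,k}|\lesssim2^{-j}\delta_k^2$. The function $\Delta_{j,k}$ is described by $j$, $k$, the functions $g_1,\dots,g_k$, and then $h_{j,k}$ and $h_{j-1,k}$. By \eqref{eq:geometric} and \eqref{eq:active}, its length $H_{j,k}$ satisfies
\[
 \sum_k\delta_k^2(H_{j,k}+t_0)\lesssim4^jL\log(1/\varepsilon)+\varepsilon^2W .
\]
On the event of Lemma~\ref{lem:union}(b), Cauchy--Schwarz and \eqref{eq:active} now give
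\begin{align*}
 \Big|\sum_{x\in A}\sigma_xq_y(x)\Big|
 &\lesssim\varepsilon W+\sum_{j=0}^J2^{-j}\sum_k\delta_k^2\sqrt{|A\cap V_k|(H_{j,k}+t_0)}\\
 &\lesssim\varepsilon W+(J+1)\sqrt{WL\log(1/\varepsilon)} .
\end{align*}
This is $O(\varepsilon W)$ by \eqref{eq:W}.
\end{proof}

Since $f^2\ge q_y$, this proposition is enough for the lower estimate. For the upper estimate we must also control the sample points at which $G$ is inaccurate.

\subsection{The exceptional energy}

\begin{proposition}[Sampling the error]\label{prop:error}
With probability at least $1-Cn^{-A_0}$,
\[
 \sum_{x\in S}(f-G)^2(x)\lesssim\varepsilon^2W+L\log^2(2+L_*)\qquad\text{for all }y\in Y(1,b).
\]
\end{proposition}

\begin{proof}
Put $M_i:=2^iM_0$, and let $\ell\ge0$ be the least index with $M_\ell\ge L_*$. For $i\le\ell$, take chains $(g_k^i)$ from Proposition~\ref{prop:approx} with $M=M_i$, and write $G_i:=g_K^i$, with $G_0=G$.

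For $i<\ell$, the sets $Z_k^i:=\{|g_k^i-g_k^{i+1}|>2\delta_k\}$ satisfy
\[
 \sum_k\delta_k^2\mu(Z_k^i)\le2e^{-M_i}b^2,\qquad\sum_k\delta_k^2H(Z_k^i)\lesssim M_iL .
\]
Apply Lemma~\ref{lem:union}(a) with $\beta=M_i/2$, and then \eqref{eq:chains}. Outside an event of probability $\ell e^{-t_0}\le n^{-A_0}$,
\begin{equation}\label{eq:links}
 \sum_S(G_{i+1}-G_i)^2\lesssim e^{-M_i/2}W+L\qquad\text{for all }y\text{ and all }i<\ell .
\end{equation}

We claim that the same estimate holds for $i=\ell$ if $G_{\ell+1}:=f$. Here we use a second sample much larger than the first, as in \cite{KPW}. Write $M=M_\ell\ge4$ and $N=\lceil e^{M/2}\rceil$, and let $S_1=S,S_2,\dots,S_N$ be independent copies. Let $c(x)$ count the copies containing $x$, and let $X$ be their union. Conditional on $c$, the events $x\in S$ are independent with probabilities $c(x)/N$.

Apply Lemma~\ref{lem:descent} with $\Lambda=\Z_n$, $X_k=X$, $\tau=1$, and $\gamma=e^{-M}/r$. With $h_0=0$, the resulting functions form a chain on $X$, and
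\[
 Z_k:=\{x\in X:|h_k-g_k^\ell|>2\delta_k\}\subseteq E_k:=\{|f-g_k^\ell|>\delta_k\}.
\]
Since $L_{n,r}\log(1/\gamma)\le L_{n,r}(M+L_r)\lesssim ML$, the sets $Z_k$ have, given $X$, lengths with $\sum_k\delta_k^2H(Z_k)\lesssim ML+\gamma|X|$. By Lemma~\ref{lem:union}(a) with $\beta=M/2$, outside an event of probability $e^{-t_0}$ we have, for all $y$ and $k$,
\[
 \frac M2|S\cap Z_k|\le|S\cap Z_k|+\sum_{j\ge2}|S_j\cap E_k|+H(Z_k)+t_0 .
\]
Absorbing the first term on the right and using \eqref{eq:chains}, we obtain
\begin{equation}\label{eq:last}
 \sum_S(f-G_\ell)^2\lesssim L+\Xi_y,\qquad\Xi_y:=\gamma|X|+\sum_{j\ge2}\sum_k\delta_k^2|S_j\cap E_k| .
\end{equation}
Suppose that $|S|\le2m$ and that $y$ is chosen from $S$ alone. Then $\mathbb E(\Xi_y\mid S)\le3Ne^{-M}W\le6e^{-M/2}W$, so $\Xi_y\le12e^{-M/2}W$ with conditional probability at least $\frac12$. If $y$ violates the claim with a sufficiently large constant, then \eqref{eq:last} fails with at least this conditional probability. The claim therefore fails with probability at most $2e^{-t_0}+\mathbb P(|S|>2m)\le3e^{-t_0}$.

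The triangle inequality in $\ell^2(S)$ now gives
\[
 \Big(\sum_S(f-G)^2\Big)^{1/2}\lesssim\sum_{i=0}^\ell\big(e^{-M_i/4}\sqrt W+\sqrt L\big)\lesssim\varepsilon\sqrt W+(\ell+1)\sqrt L ,
\]
and $\ell+1\lesssim\log(2+L_*)$.
\end{proof}

\subsection{Fourier-ratio classes and recovery}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By \eqref{eq:truncation} and Proposition~\ref{prop:truncated}, every $y\in Y(1,b)$ satisfies
\[
 \sum_Sf_y^2\ge\sum_Sq_y\ge m\int f_y^2-O(\varepsilon W).
\]
Under the additional hypothesis in (b), Proposition~\ref{prop:error} also gives
\[
 \sum_Sf_y^2\le\sum_Sq_y+4\sum_S(f_y-G)^2\le m\int f_y^2+O(\varepsilon W).
\]
Scale a nonzero $f\in\mathcal F_r$ so that $f=\sum_\xi y_\xi\chi_\xi$ with $\|y\|_2=b$. Then $y$ and $-\ii y$ belong to $Y(1,b)$, while $|f|^2=f_y^2+f_{-\ii y}^2$ and $m\int|f|^2=W$. Adding the estimates for these two vectors, and replacing $\varepsilon$ by $c_{A_0}\varepsilon$, proves the Bernoulli case.

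If $m$ is an integer, it is a mode of $|S|$, so $\mathbb P(|S|=m)\ge1/(n+1)$. Apply the Bernoulli case with exponent $A_0+1$ and condition on $|S|=m$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:recovery}]
We use the standard deduction, as in \cite{BIK}, from Theorem~\ref{thm:main}(a) with $\varepsilon=\frac18$. Put $h:=f^\sharp-f$, so that $\|T_Sh\|_2\le2\nu$. If $h\in\mathcal F_r$, then $\|h\|_2\le3\nu$. Otherwise let $T$ index the $s$ largest coordinates of $\widehat f$. Minimality gives $\|\widehat h_{T^c}\|_1\le\|\widehat h_T\|_1+2\sigma_s(\widehat f)_1$, and hence
\[
 \sqrt r\,\|h\|_2<\|\widehat h\|_1\le2\sqrt s\,\|h\|_2+2\sigma_s(\widehat f)_1 .
\]
Since $2\sqrt s\le\frac12\sqrt r$, the assertion follows.
\end{proof}

\section{Complements}\label{sec:complements}

\subsection{The matching obstruction}

Two classical arguments, one using widths and one using gaps in a random set, together cover the whole range of $r$.

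\begin{proposition}[Necessity of $r\log n$ samples]\label{prop:necessary}
There are absolute constants $c,r_0>0$ with the following property. If $r_0\le r\le n$ and $m\le\min\{cr\log n,n/2\}$, then, with probability tending to one as $n\to\infty$, some nonzero $f\in\mathcal F_r$ vanishes on the Bernoulli sample $S$.
\end{proposition}

\begin{proof}
Suppose that $r\le\sqrt n$, and put $k=\lceil4cr\log n\rceil$. With probability tending to one, $2|S|\le k$. The real vectors $\widehat f$ with $f|_S=0$ then form a subspace of $\R^n$ of codimension at most $k$. By the theorem of Garnaev and Gluskin \cite{GG}, every such subspace contains $v\ne0$ with
\[
 \|v\|_1^2\le C\max\Big\{1,\frac k{\log(en/k)}\Big\}\|v\|_2^2 .
\]
For large $n$ we have $\log(en/k)\ge\frac13\log n$, so the factor on the right is at most $r$ if $c$ is small and $r_0$ is large.

Suppose that $r>\sqrt n$, and put $w=\lceil2n/r\rceil$. The function $f=1_{[0,w)}*1_{[0,w)}$ has $\|\widehat f\|_1=\sqrt n\,w$ and $\|f\|_2^2\ge\frac23w^3$, so all its translates belong to $\mathcal F_r$. Its support is an interval of at most $6n/r$ points, which has at least $\lfloor r/6\rfloor$ disjoint translates. These miss $S$ independently, each with probability at least $e^{-12m/r}\ge n^{-12c}$. If $c<\frac1{24}$, one of them misses $S$ with probability tending to one.
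\end{proof}

\subsection{Proportional sets of characters}

For a general bounded orthonormal system of $n$ functions, the Bourgain--Talagrand selection theorem \cite{Talagrand} gives a proportional subsystem on whose span the $L^2$ and $L^1$ norms are comparable within a factor $C\sqrt{\log n\log\log n}$. Burstein, Iosevich, and Krause \cite{BIK2} recently obtained that factor for both parts of a nearly equal partition. For cyclic groups, the iterated logarithm can be removed.

\begin{corollary}[A random splitting of the characters]
Let $S$ be a uniformly random subset of $\Z_n$. With probability at least $1-Cn^{-A_0}$, every $g$ whose frequencies all lie in $S$, or all lie in $S^c$, satisfies
\[
 \|g\|_{L^2}\le C_{A_0}\sqrt{\log n}\,\|g\|_{L^1}.
\]
\end{corollary}

\begin{proof}
We may assume that $n$ is large in terms of $A_0$. Apply Theorem~\ref{thm:main}(a) to $S$ and to $S^c$, with $\varepsilon=\frac18$, $m=n/2$, and $r=c_{A_0}n/\log n$. If $g\ne0$ is as in the statement, then $\widehat g$ vanishes on one of these sets, so $\widehat g\notin\mathcal F_r$. Thus $\|g\|_1>\sqrt r\|g\|_2$, or equivalently $\|g\|_{L^2}<\sqrt{n/r}\,\|g\|_{L^1}$.
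\end{proof}

It remains open whether the upper estimate, and with it full restricted isometry, holds with $O(r\log n)$ samples. At fixed distortion, the only loss in our proof is the summation of the $\ell+1$ terms in Proposition~\ref{prop:error}.

\end{document}
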